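\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{On the Blaschke Problem for $3$-Webs:\\ Two Invariants and Order Eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there are two relative differential invariants whose vanishing
is necessary and sufficient for the linearizability of an arbitrary planar
$3$-web with nonzero curvature. They come from a universal formula that
expresses the linearizing connection through the curvature and its covariant
derivatives. We also show that linearizability is decided by the jets of order
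eight and not by those of order seven. Under a genericity condition, it is
equivalent to the vanishing of two explicit resultants of order eight.
\end{abstract}

\section{Introduction}

Let $W$ be a $3$-web, that is, a triple of pairwise transversal foliations of a
surface $M$. The web may be real and smooth, or holomorphic; in the second case
``smooth'' means holomorphic. We call $W$ \emph{linearizable} if near each point
there are coordinates in which all its leaves are straight, and
\emph{nonparallelizable} if its curvature $K$ vanishes nowhere. Orders of
invariants are counted with respect to the web function, so that $K$ has order
three.

Blaschke asked for a description of linearizable webs by differential
invariants. From a count of invariants he predicted four relations of order
nine for $3$-webs and two relations of order four for $4$-webs (see \cite{B},
\S 17 and \S 42, and the account in \cite{GL}). For $4$-webs the prediction was
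confirmed by Akivis, Goldberg and Lychagin \cite{AGL}. A $4$-web determines a
projective connection, and the two relations say that this connection is flat.

For a $3$-web, the projective connections in which the leaves are geodesics
depend on a function $\mu$, which has to be eliminated. Grifone, Muzsnay and
Saab \cite{GMS} reduced the problem to the existence of a common root of seven
polynomials with coefficients of order up to nine. The criterion of Goldberg and
Lychagin \cite{GL} requires the vanishing of more than a thousand invariants,
eighteen of order eight and the rest of order nine, and also the existence of a
real smooth solution of five algebraic equations. The two criteria disagree on
an example, which was settled in favor of \cite{GMS} in \cite{M}. For this
reason we derive all the formulae that we use. Another criterion, in the form of
two differential equations for an auxiliary function, was given by Agafonov
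\cite{A1}.

In the present paper we determine the least number and the least order of the
linearizability conditions for nonparallelizable $3$-webs.

\begin{enumerate}
\item[(i)] There is a universal polynomial $\mu_0$ in $K^{-1}$, $K$ and the
covariant derivatives of $K$ such that $\mu=\mu_0$ for every linearization of
every such web (Theorem \ref{formula}). As a consequence, \emph{linearizability
is equivalent to the vanishing of two invariants}, with no condition of
genericity, reality or smoothness of roots. These two invariants generate all
the others that vanish on linear webs, and for holomorphic webs one invariant is
not enough (Theorem \ref{two}).

\item[(ii)] \emph{Linearizability is a property of order eight.} We give an
explicit test of order eight that applies to all nonparallelizable webs, and we
prove that there is no test of order seven (Theorem \ref{eight}). If one
explicit invariant is nonzero, as it is for a generic linear web, the test
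reduces to the vanishing of two resultants of order eight (Theorem
\ref{generic}). Thus Blaschke's relations of order nine are not needed.
\end{enumerate}

Note that (i) is an existence theorem: we do not compute $\mu_0$ or bound its
order. An explicit list of polynomial invariants that works for all
nonparallelizable webs is given in Theorem \ref{explicit}. It has order $22$,
and we do not know whether this number can be lowered to eight. The test in (ii)
avoids this question by distinguishing cases.

The formula $\mu=\mu_0$ implies the uniqueness of the linearization up to
projective transformations, which was conjectured by Gronwall \cite{Gr}. Upper
bounds for the number of linearizations are surveyed in \cite{A1}, special cases
are treated in \cite{A2,A1,D,W}, and a solution is claimed in \cite{Sh}. We use
none of these results. Uniqueness alone would not give (i). We also need the
absence of infinitesimal deformations, which we prove together with uniqueness
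in Section 4, and the integrality of $\mu$ over the ring of invariants, which we
prove in Section 3.

\section{Basic Constructions}

\subsection{Structure Equations and Invariants}

We follow the notation of \cite{GL}. The web is given by $1$-forms with
$\omega_1+\omega_2+\omega_3=0$, and
\[
d\omega_i=\omega_i\wedge\gamma,\qquad d\gamma=K\,\omega_1\wedge\omega_2 .
\]
A function $h$ has \emph{weight} $w$ if it is multiplied by the $w$th power of a
function when the $\omega_i$ are divided by that function. Its covariant
derivatives have weight $w+1$ and are defined by
$dh-wh\gamma=\delta_1h\,\omega_1+\delta_2h\,\omega_2$. The curvature has weight
two.

If the foliations are the level sets of $x$, $y$ and a web function $f(x,y)$, we
can take $\omega_1=dx$ and $\omega_2=e^{\phi}dy$, where $e^\phi=f_y/f_x$ (after
changing the sign of $y$ if necessary). Then $\gamma=-\phi_xdx$ and
\begin{equation}\label{coord}
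K=e^{-\phi}\phi_{xy},\qquad \delta_1=\partial_x+w\phi_x,\qquad
\delta_2=e^{-\phi}\partial_y .
\end{equation}
Let $E$ be the derivation that multiplies a function by its weight. By
(\ref{coord}),
\begin{equation}\label{comm}
[\delta_1,\delta_2]=-KE,\qquad [E,\delta_i]=\delta_i .
\end{equation}

Formula (\ref{coord}) also shows that any finite set of the quantities
$\delta_1^i\delta_2^jK$ can take arbitrary values at a point. We put
\[
R_n=\C[K^{-1},\ \delta_1^i\delta_2^jK:\ i+j\le n-3],\qquad R=\bigcup_nR_n .
\]
An \emph{invariant of order at most $n$} is an element of $R_n$ that is
homogeneous in weight. The \emph{$n$-jet} of a nonparallelizable web at a point
is the set of values of the generators of $R_n$. The $n$-jets form a variety
$J_n$ of dimension $(n-1)(n-2)/2$.

\subsection{The Linearization Equations}

For a function $\mu$ of weight one, put
\begin{align*}
I_1(\mu)&=(\delta_1-\mu)(\delta_1\mu-2\delta_2\mu+K),\\
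I_2(\mu)&=(\delta_2+\mu)(\delta_2\mu-2\delta_1\mu+K).
\end{align*}
The next statement is known (see \cite{AGL} and \cite{GL}, Section 6) and in
substance goes back to \cite{Gr}. We shall need its proof in Section 4.

\begin{proposition}\label{basic}
The local linearizations of $W$, up to projective transformations, correspond to
the solutions (real, if $W$ is real) of the system
\begin{equation}\label{I}
I_1(\mu)=0,\qquad I_2(\mu)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Represent a local diffeomorphism into the projective plane by a vector function
$z$ with $\det(z,z_x,z_y)=1$. The coordinate curves become straight if and only
if
\begin{equation}\label{z}
z_{xx}=az_x+\alpha_1z,\qquad z_{xy}=bz_x-az_y+\alpha_2z,\qquad
z_{yy}=-bz_y+\alpha_3z
\end{equation}
for some functions $a,b,\alpha_i$. Along any parametrized curve we then have
\begin{equation}\label{geod}
\frac{\det(z,z',z'')}{\det(z,z_x,z_y)}=x'y''-y'x''-3x'y'(ax'+by').
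\end{equation}
Hence the curves $dy/dx=-e^{-\phi}$ become straight if and only if
\[
3a=\mu-\phi_x,\qquad 3b=\mu e^\phi-\phi_y
\]
for some $\mu$. The equation of straight lines takes the invariant form
\begin{equation}\label{lines}
d\log(\omega_2/\omega_1)=-\mu\,\omega_3 .
\end{equation}
The coefficients of $z_x$ and $z_y$ in the integrability conditions of (\ref{z})
give
\[
\alpha_1=2a^2-a_x,\qquad \alpha_2=a_y-b_x+ab,\qquad \alpha_3=2b^2+b_y .
\]
With these values,
\begin{align*}
(z_{xx})_y-(z_{xy})_x&=-\big[(\partial_x-3a)(2a_y-b_x)\big]z
 =\tfrac13e^{\phi}I_1(\mu)\,z,\\
(z_{yy})_x-(z_{xy})_y&=\big[(\partial_y+3b)(2b_x-a_y)\big]z
 =-\tfrac13e^{2\phi}I_2(\mu)\,z .
\end{align*}
It remains to apply the Frobenius theorem.
\end{proof}

The computations below are short in a basis adapted to the cyclic symmetry of
the web. Let $\rho=e^{2\pi i/3}$ and $\theta=\rho-\rho^2$. Define $X$, $Y$ and
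$k$ by
\[
\delta_1=X+Y,\qquad \delta_2=-\rho X-\rho^2Y,\qquad K=-\theta k .
\]
Then $[X,Y]=kE$, $\delta_1-2\delta_2=\theta(X-Y)$ and
$\delta_2-2\delta_1=\theta(\rho X-\rho^2Y)$. It follows that
$I_1=\theta(U_1-U_2)$ and $I_2=\theta(\rho U_2-\rho^2U_1)$, where
\[
U_1=X^2\mu+\mu Y\mu-Yk,\qquad U_2=Y^2\mu+\mu X\mu+Xk .
\]
So (\ref{I}) is equivalent to $U_1=U_2=0$. For a real web we have
$Y=\overline X$ and $\overline k=-k$. From now on, solutions of (\ref{I}) are
allowed to take complex values.

\section{The Obstructions for Linearizability}

\subsection{The First Obstruction}

Let $P_n=R_n[u,p,q,r]$ and $P=R[u,p,q,r]$. The new variables have weights
$1,2,2,3$ and stand for the components of
\[
s_\mu=\big(\mu,\ X\mu,\ Y\mu,\ \tfrac12(XY+YX)\mu\big).
\]
We extend $X$ and $Y$ to derivations of $P$ by
\begin{equation}\label{table}
\begin{gathered}
Xu=p,\qquad Xp=Yk-uq,\qquad Xq=r+\tfrac12ku,\\
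Yu=q,\qquad Yq=-Xk-up,\qquad Yp=r-\tfrac12ku,\\
Xr=u^2p-q^2+\tfrac52kp+\tfrac32uXk+Y^2k,\\
Yr=u^2q-p^2-\tfrac52kq-\tfrac32uYk-X^2k .
\end{gathered}
\end{equation}
The first two lines express $U_1=U_2=0$ and $[X,Y]u=ku$. Given these, the last
two lines are equivalent to $[X,Y]p=2kp$ and $[X,Y]q=2kq$. Differentiating once
more, we get
\begin{align*}
XYr&=4upq+(u^2-\tfrac52k)(r+\tfrac12ku)-\tfrac72pYk-\tfrac52qXk
      -\tfrac32uXYk-X^3k,\\
YXr&=4upq+(u^2+\tfrac52k)(r-\tfrac12ku)+\tfrac52pYk+\tfrac72qXk
      +\tfrac32uYXk+Y^3k .
\end{align*}
Therefore on $P$ we have
\begin{equation}\label{curv}
[X,Y]=kE-F\,\frac{\partial}{\partial r},
\end{equation}
where
\begin{equation}\label{F}
F=k(8r-u^3)+6pYk+6qXk+\tfrac32u(XY+YX)k+(X^3+Y^3)k .
\end{equation}
The polynomial $F\in P_6$ plays the role of the Mayer bracket in \cite{GL}.

Let $\fa_l\subset P$ be the ideal generated by the results of applying to $F$
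all words in $X,Y$ of length at most $l$, and let $\fa=\bigcup\fa_l$. By
(\ref{curv}), two words of length $l$ that differ only in the order of their
letters give the same result modulo $\fa_{l-2}$. So $\fa_l$ is generated by the
$X^iY^jF$ with $i+j\le l$. We put
\[
F_1=XF,\quad F_2=YF,\quad F_{11}=XF_1,\quad
F_{12}=\tfrac12(XF_2+YF_1),\quad F_{22}=YF_2 .
\]
Then $F_i\in P_7$, $F_{ij}\in P_8$, and
\begin{equation}\label{codazzi}
YF_{11}\equiv XF_{12},\qquad YF_{12}\equiv XF_{22}\pmod{\fa_1}.
\end{equation}

A \emph{section} is a quadruple $s=(u,p,q,r)$ of smooth complex functions of
weights $1,2,2,3$ on an open subset of $M$. Its \emph{defects} $D_1$ and $D_2$
are the vectors in $\C^4$ obtained by subtracting the right-hand sides of
(\ref{table}) from the actual derivatives $Xs$ and $Ys$. For $h\in P$ the chain
rule gives
\begin{equation}\label{chain}
X[h(s)]=(Xh)(s)+dh(D_1),\qquad Y[h(s)]=(Yh)(s)+dh(D_2),
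\end{equation}
where $dh$ is the differential in $u,p,q,r$. The sections with $D_1=D_2=0$ are
exactly the $s_\mu$ with $\mu$ a solution of (\ref{I}). By (\ref{curv}), all
elements of $\fa$ vanish on them.

These computations are purely algebraic. Let
$R\{\mu\}=R[\delta_1^i\delta_2^j\mu:\ i,j\ge0]$, and let $\mathfrak i$ be its
ideal generated by $I_1(\mu)$, $I_2(\mu)$ and their covariant derivatives. Then
$(u,p,q,r)\mapsto s_\mu$ and $\mu\mapsto u$ define mutually inverse isomorphisms
\begin{equation}\label{iso}
P/\fa\cong R\{\mu\}/\mathfrak i
\end{equation}
of $R$-algebras, and they commute with $X$ and $Y$.

\subsection{Linear 3-Webs}

For $n\ge6$, let $Z_n\subset J_n\times\C^4$ be given by the equations
$X^iY^jF=0$, $i+j\le n-6$. In $X^iY^jF$ the highest derivatives of $k$ occur
only through $X^iY^j(X^3+Y^3)k$. Hence the equations can be solved successively
for $(n-4)(n-5)/2$ of the derivatives of $k$. It follows that they generate the
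ideal of $Z_n$, and that $Z_n$ is irreducible of dimension $3n-5$. A point of
$Z_n$ is called \emph{real} if its jet is real, $u$ and $r$ are real, and
$q=\overline p$.

\begin{lemma}\label{linear}
Every point of $Z_n$ consists of the $n$-jet of a linear web and the value of
$s_\mu$ for that web. A real point comes from a real linear web.
\end{lemma}

\begin{proof}
In affine coordinates $\xi,\eta$ a linear web is given by three slopes
$\lambda_j$ that satisfy
$\partial_\xi\lambda_j+\lambda_j\partial_\eta\lambda_j=0$. They can be
prescribed freely on the line $\xi=0$. Put $c_1=\lambda_2-\lambda_3$,
$c_2=\lambda_3-\lambda_1$, $c_3=\lambda_1-\lambda_2$, $\Pi=c_1c_2c_3$ and
$\omega_j=c_j(d\eta-\lambda_jd\xi)/\Pi$. Then (cf.\ \cite{A1,D})
\[
\gamma=-\sum\partial_\eta\lambda_j\,d\xi,\qquad
K=-\Pi\sum\partial_\eta^2\lambda_j,\qquad
\mu=\sum c_j\,\partial_\eta\lambda_j .
\]
The last formula is (\ref{lines}) for the lines $\xi=\mathrm{const}$. Put
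$t_{j,w}=c_j(\Pi/c_j)^{w-1}\partial_\eta^w\lambda_j$. Then
$\mu=\sum t_{j,1}$, $K=-\sum t_{j,2}$, and $dt_{j,w}=t_{j,w+1}\omega_j$ up to
terms that contain only derivatives of the slopes of order at most $w$.

Fix distinct real values $\lambda_j(0)$. For $w=1,\dots,n-1$ in turn, we choose
the values $t_j=t_{j,w}(0)$ so that the coordinates of weight $w$ take the
required values. Up to terms that have already been fixed, these coordinates are
\begin{align*}
w=1:&\quad \mu=t_1+t_2+t_3,\\
w=2:&\quad (K,\delta_1\mu,\delta_2\mu)=(-t_1-t_2-t_3,\ t_1-t_3,\ t_2-t_3),\\
w=3:&\quad (\delta_1K,\delta_2K,r)=
 \big(t_3-t_1,\ t_3-t_2,\ \tfrac13(t_1+t_2+t_3)\big).
\end{align*}
So the choice is possible for $w\le3$.

Let $w\ge4$, and first take $t_j=0$. The coordinates of lower weight already
agree. Hence, by (\ref{comm}), the difference between the required and the
actual derivatives of $K$ of order $w-2$ is a symmetric tensor. Both sets of
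values satisfy the equations of $Z_n$, so this tensor annihilates the multiples
of the cubic polynomial $X^3+Y^3=\delta_1\delta_2(\delta_1-\delta_2)$. Such
tensors form a space of dimension three with basis $\omega_j^{w-2}$, $j=1,2,3$.
The choice of the $t_j$ adds $-\sum t_j\omega_j^{w-2}$ to the actual
derivatives, so it can remove the difference. For real data all the choices are
real.
\end{proof}

\subsection{Leading Terms of the Higher Obstructions}

Define a derivation $V$ and a polynomial $\Delta$ by
\[
Vh=\frac{\partial(h,F,F_1,F_2)}{\partial(u,p,q,r)},\qquad
\Delta=(VF_{11})(VF_{22})-(VF_{12})^2 .
\]
The terms of order eight in $F_{ij}$ come from the last term of (\ref{F}) and do
not contain $u,p,q,r$. Hence $\Delta\in P_7$. This fact will be essential in
Section 6.

Give $u,p,q,r$ the \emph{degrees} $1,2,2,3$, and give the elements of $R$ degree
zero. By (\ref{table}), the leading forms of $F,F_i,F_{ij}$ are $kg$, $kg_i$,
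$kg_{ij}$, where
\begin{gather*}
g=8r-u^3,\qquad g_1=5u^2p-8q^2,\qquad g_2=5u^2q-8p^2,\\
g_{11}=10up^2-5u^3q-16qr,\qquad g_{22}=10uq^2-5u^3p-16pr,\\
g_{12}=26upq+5u^2r .
\end{gather*}
The set $g=g_1=g_2=0$ consists of four curves parametrized by $u$. On them
$r=u^3/8$, and the other values are as follows, where $\zeta^3=1$:
\begin{equation}\label{four}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
(p,q)&\partial(g,g_1,g_2)/\partial(p,q,r)&(g_{11},g_{12},g_{22})\\ \hline
(0,0)&200u^4&\frac58u^5\,(0,1,0)\\
\frac58u^2(\zeta,\zeta^2)&-600u^4&\frac{15}{32}u^5\,(-\zeta^2,23,-\zeta)
\end{array}
\end{equation}

\begin{lemma}\label{finite}
\begin{enumerate}
\item[$(a)$] The algebra $\mathcal A=P_8/(F,F_1,F_2,F_{12})$ is a free
$R_8$-module of rank $20$. The algebra $\mathcal D=P_7/(F,F_1,F_2,\Delta)$ is a
free $R_7$-module of rank $64$.
\item[$(b)$] Fix a $7$-jet. For large $|u|$, the curve
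$C=\{F=F_1=F_2=0\}\subset\C^4$ consists of four branches. On each of them
$p/u^2$, $q/u^2$, $r/u^3$ are holomorphic functions of $1/u$, with the limits
given by one of the four curves $(\ref{four})$, and $\Delta\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivation $V$ raises degrees by at most three. Its leading part is
$k^3V^0$, where $V^0$ is defined in the same way by $g,g_1,g_2$. The field $V^0$
is tangent to the four curves, and $V^0u$ is the middle column of (\ref{four}).
So on these curves the part of $\Delta$ of top degree $16$ equals
$k^8(5V^0u/u)^2(g_{11}g_{22}-g_{12}^2)$, which is nonzero for $u\ne0$.

Thus, in both cases of $(a)$, the four leading forms are powers of $k$ times
forms with constant coefficients whose only common zero is the origin. They
therefore form a regular sequence and generate the ideal of all leading forms.
So a monomial basis of the quotient by them is a basis of $\mathcal A$,
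respectively $\mathcal D$. The ranks are $3\cdot4\cdot4\cdot5/12=20$ and
$3\cdot4\cdot4\cdot16/12=64$.

In $(b)$, the four branches are given by the implicit function theorem and the
middle column of (\ref{four}). There are no further points: for fixed $u$, the
elimination of $r$ leaves two equations in $p,q$ whose quadratic parts are
$-8kq^2$ and $-8kp^2$.
\end{proof}

We denote by $C_0$ the branch on which $p/u^2$ and $q/u^2$ tend to zero.

\begin{corollary}\label{jets}
Every $7$-jet is the jet of a linear web, which can be taken real if the jet is
real. For $n\ge8$, the $n$-jets of holomorphic linearizable webs form an
irreducible closed subvariety $\Sigma_n\subset J_n$ of dimension $3n-5$. Its
codimension is $2$ for $n=8$, $6$ for $n=9$, and larger for $n>9$.
\end{corollary}

\begin{proof}
We apply Lemma \ref{linear}. The fiber of $Z_7$ over a $7$-jet is the nonempty
curve $C$. If the jet is real, the involution
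$(u,p,q,r)\mapsto(\overline u,\overline q,\overline p,\overline r)$ preserves
$C$ and hence $C_0$. So the points of $C_0$ with $u$ real are real. For $n\ge8$
the projection $Z_n\to J_n$ is finite by Lemma \ref{finite}$(a)$, and $\Sigma_n$
is its image.
\end{proof}

\section{Rigidity of Linearizations}

Let $\Lambda=\C[\varepsilon]/(\varepsilon^2-c\varepsilon)$, where $c=0$ or
$c=1$. We call $h_0$ and $h_1$ the first and second \emph{components} of
$h_0+\varepsilon h_1$. For $c=1$, a $\Lambda$-valued solution
$\mu+\varepsilon\nu$ of (\ref{I}) is a pair of solutions $\mu$, $\mu+\nu$. For
$c=0$, it is a solution together with an infinitesimal deformation.

The starting point of the next proof is the known observation that two
linearizations determine the web through a cubic form (see \cite{W}).

\begin{theorem}\label{rigid}
Suppose that for a germ of a holomorphic $3$-web the system $(\ref{I})$ has a
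holomorphic $\Lambda$-valued solution $\mu+\varepsilon\nu$ with
$\nu\not\equiv0$. Then $K\equiv0$.
\end{theorem}

\begin{proof}
\emph{Step 1: a linearization over $\Lambda$.} The computation in Proposition
\ref{basic} is valid over $\Lambda$, so the linear system (\ref{z}) formed with
$\mu+\varepsilon\nu$ is integrable. Take three scalar solutions $z_0,z_1,z_2$
whose initial data at the origin lie in $\C$, and put $\xi=z_1/z_0$,
$\eta=z_2/z_0$. We choose the data so that at the origin $z_0=1$, $\xi=\eta=0$,
$d\xi\wedge d\eta\ne0$, and $d\xi$ is nonzero on the three directions of the
web. The left-hand side of (\ref{geod}) equals
\begin{equation}\label{quot}
\frac{\xi'\eta''-\eta'\xi''}{\xi_x\eta_y-\xi_y\eta_x},
\end{equation}
and it vanishes along the leaves. Hence, if $v_i$ is a nonvanishing vector field
tangent to the $i$th foliation, the $\Lambda$-valued functions
\begin{equation}\label{lk}
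\lambda_i=\frac{v_i\eta}{v_i\xi},\qquad \kappa_i=\eta-\lambda_i\xi
\end{equation}
are constant on its leaves. At the origin the $\lambda_i$ are distinct complex
numbers, and $d\kappa_i=d\eta-\lambda_id\xi$. So the first component $x_i$ of
$\kappa_i$ is a coordinate on the space of leaves, and any two of $x_1,x_2,x_3$
are coordinates on $M$.

By (\ref{geod}), the second component of (\ref{quot}) is the cubic form
$e^{-\phi}\nu\,\omega_1\omega_2\omega_3$. If $x,y$ are replaced by other
coordinates on $M$, then (\ref{quot}) is multiplied by a $\C$-valued Jacobian.
So in all coordinates its second component is a multiple of
$\omega_1\omega_2\omega_3$ that does not vanish identically.

\emph{Step 2: three Riemann surfaces.} Let $\mathcal S$ be the set of germs of
injective holomorphic maps $(\C,0)\to(\mathbb P^1)^4$, taken up to a change of
parameter. As in the classical construction of an analytic configuration
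\cite{We}, $\mathcal S$ is a Hausdorff complex manifold of dimension one, with a
tautological map to $(\mathbb P^1)^4$. A nonconstant holomorphic map from a
connected Riemann surface to $(\mathbb P^1)^4$ lifts uniquely to $\mathcal S$,
because each of its germs factors uniquely through the normalization of its
image.

The four components of $\lambda_i$ and $\kappa_i$, as functions of $x_i$, define
a point of $\mathcal S$. Let $S_i$ be the connected component of this point. The
four functions extend meromorphically to $S_i$. One of them is $x_i$, so
$\partial/\partial x_i$ extends to a meromorphic vector field on $S_i$.

\emph{Step 3: each leaf gives an isomorphism.} Let $\{i,j,l\}=\{1,2,3\}$. By
means of $(x_i,x_j)$, identify the germ of $M$ with the germ of $S_i\times S_j$
at its base point. The field $\mathcal M$ of meromorphic functions on
$S_i\times S_j$ is stable under $\partial/\partial x_i$ and
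$\partial/\partial x_j$. Since
\[
\xi=\frac{\kappa_j-\kappa_i}{\lambda_i-\lambda_j},\qquad
\eta=\lambda_i\xi+\kappa_i,
\]
the components of $\xi$ and $\eta$ lie in $\mathcal M$. Hence so do the
coefficients of the cubic form of Step 1, computed in the coordinates $x_i,x_j$.
If the $l$th foliation is $dx_i+h\,dx_j=0$, this form is a nonzero multiple of
$dx_i\,dx_j\,(dx_i+h\,dx_j)$. Therefore $h\in\mathcal M$. Taking
$v_l=h\,\partial/\partial x_i-\partial/\partial x_j$ in (\ref{lk}), we see that
the four components of $\lambda_l$ and $\kappa_l$ lie in $\mathcal M$.

These four functions are holomorphic near the base point. So for small $a$ their
polar sets do not contain $\{x_i=a\}\times S_j$, and their restrictions define a
holomorphic map $S_j\to(\mathbb P^1)^4$. This map is nonconstant and lifts to a
map $S_j\to S_l$. Near the base point, the lift is the correspondence
$x_j\mapsto x_l$ along the leaf $x_i=a$. Exchanging $j$ and $l$, we get a map
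$S_l\to S_j$. The two maps are mutually inverse near the base points, and hence
everywhere. Thus the correspondence along each leaf extends to an isomorphism
$S_j\to S_l$.

\emph{Step 4: uniformization.} The universal covering of $S_i$ is the sphere,
the plane or the disc. Replace $x_i$ by the local coordinate that comes from
this covering, and write the web as $x_3=f(x_1,x_2)$. Isomorphisms lift to
M\"obius maps of the coverings. So, by Step 3, $f$ is a M\"obius function of
each variable when the other is fixed.

It follows that $\psi=f_{x_1}/f_{x_2}$ is a polynomial of degree at most two in
$x_2$, and that $1/\psi$ is a polynomial of degree at most two in $x_1$.
Interpolation at three values of $x_2$ gives $\psi=A(x_1,x_2)/B(x_1)$ with
polynomials $A$ and $B$. In the same way
$1/\psi=\tilde A(x_1,x_2)/\tilde B(x_2)$. Then $A\tilde A=B(x_1)\tilde B(x_2)$.
By unique factorization, $\psi$ is a function of $x_1$ times a function of
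$x_2$. Hence $(\log\psi)_{x_1x_2}=0$, and $K\equiv0$ by (\ref{coord}).
\end{proof}

To apply this theorem to jets, we need a special case of Cartan's existence
theorem for structure equations. We include a proof.

\begin{lemma}\label{cartan}
Let $\mathcal B\ne0$ be a finitely generated commutative $\C$-algebra, graded by
integer weights. Suppose that it has an element $K$ of weight two and
derivations $\delta_1,\delta_2$ that satisfy $(\ref{comm})$. Then there are a
germ of a holomorphic web and a unital homomorphism from $\mathcal B$ to germs
of holomorphic functions that takes $K$ to the curvature and the $\delta_i$ to
the covariant derivatives.
\end{lemma}

\begin{proof}
In characteristic zero, derivations preserve the nilradical. So
$\delta_1,\delta_2,E$ are holomorphic vector fields near a smooth point of the
reduced variety of $\mathcal B$, where we fix local coordinates. Let
$\sigma_0(x)$ be an integral curve of $\delta_1$. The problem
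\[
\sigma_y=e^\phi\delta_2(\sigma),\qquad
\phi_y=\int_0^xe^\phi K(\sigma)\,dx,\qquad (\sigma,\phi)|_{y=0}=(\sigma_0,0)
\]
is a holomorphic ordinary differential equation in $y$, with values in a Banach
space of bounded holomorphic functions of $x$. So it has a holomorphic solution.
The vector $\beta=\sigma_x-\delta_1(\sigma)+\phi_xE(\sigma)$ vanishes for $y=0$.
If $\delta_2'$ denotes the Jacobian matrix of the field $\delta_2$, then
\[
e^{-\phi}\beta_y=\delta_2'\beta+\big([\delta_1,\delta_2]+KE\big)
 +\phi_x\big(\delta_2-[E,\delta_2]\big)=\delta_2'\beta .
\]
Hence $\beta=0$. By (\ref{coord}), the web defined by $\phi$ and the
homomorphism $h\mapsto h\circ\sigma$ have the required properties.
\end{proof}

\section{Differential Invariants for Linearizability}

\subsection{The Universal Formula}

\begin{theorem}\label{formula}
There is an invariant $\mu_0$ of weight one, which is a polynomial with rational
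coefficients in $K^{-1}$ and the $\delta_1^i\delta_2^jK$, such that
$\mu-\mu_0\in\mathfrak i$. In particular, for every nonparallelizable $3$-web,
every local solution of $(\ref{I})$ is equal to $\mu_0$.
\end{theorem}

\begin{proof}
We claim that the map $R\to\mathcal Q=P/\fa$ is onto. Suppose that it is not. By
Lemma \ref{finite}$(a)$, $\mathcal Q$ is a finitely generated $R$-module. By
Nakayama's lemma, there is then a maximal ideal $\mathfrak m\subset R$ for which
$R/\mathfrak m\to\mathcal Q/\mathfrak m\mathcal Q$ is not onto. The field
$R/\mathfrak m$ has at most countable dimension over $\C$, so it equals $\C$.
Thus $\mathcal Q/\mathfrak m\mathcal Q$ is a $\C$-algebra of finite dimension at
least two. Such an algebra maps onto $\Lambda$, with $c=0$ if it is local and
with $c=1$ otherwise. We obtain a surjection $\pi:P\to\Lambda$ with $\pi(\fa)=0$
and $\pi(R)=\C$.

Let $\tilde P=P[\dot u,\dot p,\dot q,\dot r]$, where the new variables have
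weights $1,2,2,3$. Let $\iota:P\to\tilde P\otimes\Lambda$ be the homomorphism of
$R$-algebras given by
$u\mapsto u+\varepsilon\dot u,\ \dots,\ r\mapsto r+\varepsilon\dot r$. Extend
$X$ and $Y$ to $\tilde P$ so that they commute with $\iota$. Let $\mathcal B_0$
be the quotient of $\tilde P$ by the components of all elements of $\iota(\fa)$.
It is a graded algebra with derivations $X,Y$, and $[X,Y]=kE$ on it by
(\ref{curv}). Moreover, $u+\varepsilon\dot u$ satisfies (\ref{I}) in
$\mathcal B_0\otimes\Lambda$.

The map $\pi|_R$ and the components of $\pi(u),\dots,\pi(r)$ define a
homomorphism $\mathcal B_0\to\C$. Since $\pi$ is onto, this homomorphism does
not kill all of $\dot u,\dot p,\dot q,\dot r$. But $\dot p=X\dot u$,
$\dot q=Y\dot u$, $\dot r=\frac12(XY+YX)\dot u$, and derivations preserve the
nilradical. So $\dot u$ is not nilpotent, and
$\mathcal B=\mathcal B_0[\dot u^{-1}]\ne0$.

Next we show that $\mathcal B$ is finitely generated (for $c=1$, compare the
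closed structure equations in \cite{A1,W}). The second component of $\iota(F)$
is $\frac32\dot u\,(XY+YX)k$ plus a polynomial in $k,Xk,Yk$ and the eight
variables $u,\dots,\dot r$. Let $l\ge4$. Differentiate this relation $l-2$
times, and differentiate $F=0$ $l-3$ times. By (\ref{table}), the derivatives of
order $j$ of the eight variables contain derivatives of $k$ of order at most
$j+1$. Also, every monomial of degree $l$ in commuting variables $X,Y$ lies in
the ideal $(XY,\ X^3+Y^3)$. Hence in $\mathcal B$ all derivatives of $k$ of
order $l$ are polynomials in the lower derivatives, the eight variables and
$\dot u^{-1}$. So $\mathcal B$ is generated by $R_6$, the eight variables and
$\dot u^{-1}$.

The elements $K$ and $\dot u$ are invertible in $\mathcal B$. So Lemma
\ref{cartan} gives a holomorphic web with $K\ne0$ and a solution
$\mu+\varepsilon\nu$ with $\nu\ne0$. This contradicts Theorem \ref{rigid} and
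proves the claim.

By the claim and (\ref{iso}), $\mu-\mu_0\in\mathfrak i$ for some $\mu_0\in R$.
The ideal $\mathfrak i$ is homogeneous, so we may keep only the part of $\mu_0$
of weight one. The generators of $\mathfrak i$ have rational coefficients, so we
may also apply a $\mathbb Q$-linear projection $\C\to\mathbb Q$ to all
coefficients.
\end{proof}

\subsection{Two Invariants}

Equation (\ref{lines}) with $\mu=\mu_0$ attaches a projective connection to
every nonparallelizable $3$-web. The obstructions to its flatness are the
invariants
\[
L_1=I_1(\mu_0),\qquad L_2=I_2(\mu_0).
\]
By (\ref{iso}), they lie in $\fa\cap R$.

\begin{theorem}\label{two}
\begin{enumerate}
\item[$(a)$] A nonparallelizable $3$-web, smooth or holomorphic, is linearizable
if and only if $L_1=L_2=0$.
\item[$(b)$] Every invariant that vanishes on all holomorphic linear webs is an
$R$-linear combination of $L_1$, $L_2$ and their covariant derivatives.
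\item[$(c)$] The linearizability of nonparallelizable holomorphic webs is not
equivalent to the vanishing of a single invariant.
\end{enumerate}
\end{theorem}

\begin{proof}
$(a)$ If the web is linearizable, then (\ref{I}) has local solutions, and they
equal $\mu_0$. Conversely, if $L_1=L_2=0$, then $\mu_0$ is a smooth solution,
and it is real if the web is real. Now apply Proposition \ref{basic}.

$(b)$ By Lemma \ref{linear}, such an invariant vanishes on some $Z_n$. So it
lies in $\fa$, and hence in $\mathfrak i$. Substitute $\mu=\mu_0$ in its
expression through the generators of $\mathfrak i$.

$(c)$ Suppose that $L$ is such an invariant and has order exactly $n$. By
Corollary \ref{jets}, $L\ne0$ and $n\ge8$. Take an irreducible factor $L'$ of
$L$ of order $n$. By (\ref{coord}), $L'=0$ is one differential equation for
$\phi$, and its symbol is nonzero at a generic point of the hypersurface
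$\{L'=0\}\subset J_n$. By the Cauchy--Kovalevskaya theorem, each such point is
the jet of a web with $L\equiv0$. So this hypersurface lies in $\Sigma_n$, which
has codimension at least two. This is a contradiction.
\end{proof}

We shall use the following consequence several times.

\begin{corollary}\label{dense}
Let $W$ be nonparallelizable. If $(\ref{I})$ has a complex solution near each
point of a dense subset of $M$, then $W$ is linearizable near every point of
$M$.
\end{corollary}

\begin{proof}
By Theorem \ref{formula}, $L_1$ and $L_2$ vanish on a dense set, and hence
everywhere.
\end{proof}

\subsection{Resultants}

For $h\in P$, let $[h]$ be the $20\times20$ matrix of multiplication by $h$ in a
monomial basis of $R\otimes_{R_8}\mathcal A$. Its entries lie in $R$, and they
lie in $R_8$ if $h\in P_8$. At a point of $M$, let $s_1,\dots,s_{20}$ be the
solutions of
\begin{equation}\label{twenty}
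F=F_1=F_2=F_{12}=0,
\end{equation}
counted with multiplicities. At this point the matrices $[h]$ can be made
triangular simultaneously, with diagonal entries $h(s_1),\dots,h(s_{20})$.

Following the construction of generalized resultants in \cite{GL}, we get an
explicit criterion with no side conditions.

\begin{theorem}\label{explicit}
A nonparallelizable $3$-web is linearizable if and only if all coefficients of
the polynomial
\[
\det\sum_{i+j\le16}\tau_{ij}\,[X^iY^jF]
\]
in the variables $\tau_{ij}$ vanish. These coefficients are invariants of order
at most $22$.
\end{theorem}

\begin{proof}
The condition says that $\fa_{16}$ has a zero in $\C^4$ over each point of $M$.
So it is necessary. To prove that it is sufficient, let $n_l(m)$ be the
codimension of the ideal of $\C[u,p,q,r]$ obtained from $\fa_l$ at the point
$m$.

First, $n_2\le14$. Indeed, the graded algebra $\C[u,p,q,r]/(g,g_1,g_2)$ has
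dimensions $1,1,3,3,4,4,\dots$. In each degree $\ge4$ it is identified with the
space of functions on the four points $u=1$ of the curves (\ref{four}). The
functions $g_{11},g_{12},g_{22},pg_{11}$ are independent on these points. So the
quotient by the $g_{ij}$ has dimension $1+1+3+3+4+1+1=14$, and this bounds
$n_2$.

The numbers $n_2\ge\dots\ge n_{16}\ge1$ are coranks of matrices with smooth
entries. So they are locally constant on a dense open set. Near a point of this
set we have $n_l=n_{l+1}$ for some $l$ with $2\le l\le15$. There each element of
$\fa_{l+1}$ is a combination of elements of $\fa_l$ whose coefficients are
smooth functions on $M$. Differentiating these relations, we see that the same
is true for each element of $\fa$. So $\fa$ has a zero over this point. Since
$L_1,L_2\in\fa\cap R$, they vanish on a dense set, and Theorem \ref{two}
applies.
\end{proof}

\section{Conditions of Order Eight and the Blaschke Conjecture}

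\subsection{Two Resultants of Order Eight}

The next lemma explains why the conditions of order nine can be dropped.

\begin{lemma}\label{horizontal}
Suppose that $F$, $F_i$ and $F_{ij}$ vanish on a section $s$, and that
$\Delta(s)$ vanishes nowhere. Then $s=s_\mu$ for a solution $\mu$ of
$(\ref{I})$.
\end{lemma}

\begin{proof}
By (\ref{chain}), the defects $D_1$ and $D_2$ are annihilated by $dF$, $dF_1$
and $dF_2$. Since $\Delta\ne0$, the vector $V$ is nonzero. So these three
differentials are independent, and $V$ spans their common kernel. Thus
$D_i=e_iV$ for some functions $e_1,e_2$. Now apply (\ref{chain}) to the $F_{ij}$
and use (\ref{codazzi}). The terms of order nine cancel, and we get
\[
e_2\,VF_{11}=e_1\,VF_{12},\qquad e_2\,VF_{12}=e_1\,VF_{22}.
\]
The determinant of this system is $\pm\Delta$. Hence $e_1=e_2=0$.
\end{proof}

Let $\operatorname{adj}$ denote the adjugate matrix. For $h\in\{1,u,p,q,r\}$ we
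put
\begin{gather*}
N_1=\det[F_{11}]=\prod_aF_{11}(s_a),\qquad
N_2=\det[F_{22}]=\prod_aF_{22}(s_a),\\
\Theta_h=\operatorname{tr}\big([h\Delta]\operatorname{adj}[F_{11}F_{22}]\big)
 =\sum_ah(s_a)\Delta(s_a)\prod_{b\ne a}F_{11}(s_b)F_{22}(s_b),
\end{gather*}
and $\Theta=\Theta_1$. All of these are invariants of order at most eight.

\begin{theorem}\label{generic}
Let $W$ be a nonparallelizable $3$-web with $\Theta\ne0$ on a dense set. Then
$W$ is linearizable if and only if
\[
N_1=N_2=0,
\]
and in this case $\mu=\Theta_u/\Theta$. The invariant $\Theta$ is nonzero for a
generic linear web, real or holomorphic.
\end{theorem}

\begin{proof}
If $W$ is linearizable, then $s_\mu$ is one of the $s_a$, and so $N_1=N_2=0$.

Conversely, let $N_1=N_2=0$, and take a point where $\Theta\ne0$. Some term of
the sum $\Theta$ is nonzero, say the one with $a=1$. Then $\Delta(s_1)\ne0$, and
$F_{11}F_{22}\ne0$ at $s_2,\dots,s_{20}$. Hence $F_{11}(s_1)=F_{22}(s_1)=0$, and
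the terms with $a\ne1$ vanish in all the sums $\Theta_h$. So
$s_1=(\Theta_u,\Theta_p,\Theta_q,\Theta_r)/\Theta$ is a smooth section over
$\{\Theta\ne0\}$. Lemma \ref{horizontal} and Corollary \ref{dense} now apply.

For a linear web, $\Theta$ is a rational function of the Taylor coefficients of
the slopes. So, by Lemma \ref{linear}, the last statement will follow once we
find a point of $Z_8$ with $\Theta\ne0$. Fix a $7$-jet with $Xk\ne0$ and
$Yk\ne0$. From (\ref{table}) and (\ref{F}) we find, omitting terms of lower
degree,
\begin{align*}
F_1&=kg_1+(14r-u^3)Xk-6uq\,Yk+\cdots,\\
F_{11}&=kg_{11}+(16u^2p-22q^2)Xk-6(pq+ur)Yk+\cdots .
\end{align*}
The corresponding terms of $F_2$ and $F_{22}$ are obtained by exchanging $X$
with $Y$ and $p$ with $q$. On the branch $C_0$ we have $p,q=O(u)$ and
$r=u^3/8+O(u^2)$. So $F_1=F_2=0$ gives
\[
kp=-\tfrac3{20}uXk+O(1),\qquad kq=-\tfrac3{20}uYk+O(1).
\]
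On $C_0$ we also have $F_{11}=-7u^3kq-\frac34u^4Yk+O(u^3)$, and similarly for
$F_{22}$. Therefore
\begin{equation}\label{asym}
F_{11}=\tfrac3{10}u^4Yk+O(u^3),\qquad F_{22}=\tfrac3{10}u^4Xk+O(u^3)
\qquad\text{on }C_0 .
\end{equation}

A change of the $8$-jet over our $7$-jet adds three arbitrary constants to the
$F_{ij}$. Let $s_1\in C_0$ be the point with $u=t$, where $t$ is large, and
choose the constants so that all $F_{ij}(s_1)=0$. Thus each $F_{ij}$ is replaced
by $F_{ij}-F_{ij}(s_1)$. By (\ref{four}), the new $F_{12}$ has five zeros on
each of the four branches, with $|u|$ of the order of $t$. These are all the
twenty solutions of (\ref{twenty}).

At the fifteen solutions outside $C_0$, the new $F_{11}$ and $F_{22}$ have the
exact order $t^5$ by (\ref{four}) and (\ref{asym}). At the four solutions on
$C_0$ other than $s_1$, the ratio $u/t$ tends to a fifth root of unity
$\alpha\ne1$. Since $\alpha^4\ne1$, the new $F_{11}$ and $F_{22}$ have the exact
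order $t^4$ there by (\ref{asym}). Finally, $\Delta(s_1)\ne0$ by Lemma
\ref{finite}$(b)$. Hence $\Theta\ne0$ for large $t$.
\end{proof}

\textbf{Remark.} By Corollary \ref{jets}, the codimension of the linearizable
jets grows by four from order eight to order nine, which is the number of
relations that Blaschke predicted. Theorem \ref{generic} shows that, for
$\Theta\ne0$, these four relations follow from the two equations of order eight.

\subsection{A Procedure of Order Eight for All Webs}

Lemma \ref{horizontal} says nothing when $\Delta=0$. But in that case the point
$s$ is already algebraic over the $7$-jet, so its derivatives have order eight.
To make this precise, for $h\in\{u,p,q,r\}$ let $\chi_h\in R_7[T]$ be the
characteristic polynomial of multiplication by $h$ in $\mathcal D$. It is monic,
and $\chi_h(h)$ vanishes wherever $F=F_1=F_2=\Delta=0$.

We apply the following test at a point $m\in M$.

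\begin{enumerate}
\item Find the solutions $s\in\C^4$ of $F=F_1=F_2=F_{11}=F_{12}=F_{22}=0$. There
are finitely many of them.
\item If $\Delta(s)\ne0$, accept $s$.
\item If $\Delta(s)=0$, let $e_h\ge1$ be the multiplicity of the root $h(s)$ of
$\chi_h$ at $m$, and put $G_h=\chi_h^{(e_h-1)}(h)\in P_7$. Accept $s$ if
$(XG_h)(s)=(YG_h)(s)=0$ for all four $h$.
\item The point $m$ \emph{passes} if some $s$ is accepted.
\end{enumerate}

Only elements of $P_8$ occur here. So the outcome depends only on the $8$-jet at
$m$, and the jets that pass form a constructible subset of $J_8$.

\begin{theorem}\label{eight}
A nonparallelizable $3$-web is linearizable if and only if the points that pass
the test are dense in $M$. The order eight cannot be lowered: there is no
semialgebraic set $\mathcal C$ of $7$-jets such that linearizability is
equivalent to the $7$-jet lying in $\mathcal C$ at a dense set of points.
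\end{theorem}

\begin{proof}
Let $W$ be linearizable, and put $s=s_\mu$. The points with $\Delta(s)\ne0$
pass. In the interior of the set $\Delta(s)=0$, the multiplicities $e_h$ are
bounded and upper semicontinuous. So they are locally constant on a dense open
subset of this interior. There $G_h(s)\equiv0$, and (\ref{chain}) shows that $s$
is accepted.

Conversely, suppose that the points that pass are dense, and let $U\subset M$ be
any nonempty open set. For a monic polynomial with smooth coefficients, the
number of distinct roots is locally constant on a dense open set, and the roots
are smooth there. Apply this to the characteristic polynomials of
$[u],[p],[q],[r]$. After shrinking $U$, we get finitely many sections whose
values include all solutions of (\ref{twenty}) over $U$.

There are finitely many ways of being accepted: in step 2, or in step 3 with
given numbers $e_h$. So one of these sections, say $s$, is accepted in one and
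the same way on a set that is dense in some nonempty open $U'\subset U$. By
continuity, the equations involved hold on all of $U'$. After shrinking $U'$
around a point of this set, the inequalities involved hold on $U'$ as well.

In the case of step 2, the defects of $s$ vanish by Lemma \ref{horizontal}. In
the case of step 3, the polynomials $G_h$, $XG_h$ and $YG_h$ vanish on $s$. So
(\ref{chain}) gives
\[
0=dG_h(D_i)=\chi_h^{(e_h)}(h(s))\,dh(D_i),\qquad h=u,p,q,r .
\]
The first factor is nonzero, and again $D_1=D_2=0$. Thus (\ref{I}) has a
solution on $U'$. Since $U$ was arbitrary, $W$ is linearizable by Corollary
\ref{dense}.

Finally, suppose that a set $\mathcal C$ as in the statement exists. Every
$7$-jet is attained by a linear web (Corollary \ref{jets}), so $\mathcal C$ is
dense. Being semialgebraic, it has nonempty interior. Choose an $8$-jet outside
$\Sigma_8$ that lies over this interior, real if we deal with real webs. A web
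with this jet is not linearizable, although its $7$-jets lie in $\mathcal C$ on
a whole neighborhood. This is a contradiction.
\end{proof}

\textbf{Remark.} Let $n_0$ be the least $n$ such that every nonparallelizable
web whose $n$-jet at each point is the jet of a linear web is linearizable.
Corollary \ref{jets} and Theorem \ref{explicit} give $8\le n_0\le22$. We have
not determined $n_0$. The equality $n_0=8$ would mean that the additional
equations in step 3 can be omitted.

\subsection{Examples}

\textbf{Example 1.} The criteria of \cite{GL} and \cite{GMS} disagree on the web
function $f=(x+y)e^{-x}$. Put $t=1-x-y$. Then $e^\phi=1/t$ and $K=\phi_x=1/t$.
For $\mu=-1$ we get $\delta_1\mu=-K$ and $\delta_2\mu=0$. So $I_1=0$ and
$I_2=3(\delta_2K-K)=0$. Thus the web is linearizable, in agreement with
\cite{GMS,M}, and $\mu_0=-1$ for it in this normalization.

\medskip

\textbf{Example 2.} For smooth webs, the hypothesis $K\ne0$ cannot be removed
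from Theorem \ref{two}. Let $b(x)=e^{-1/x^2}$, $b(0)=0$, and consider near the
origin the smooth web function
\[
f=x+y+b(x)y\quad(x\ge0),\qquad f=\log\big(e^{x+y}+b(x)\big)\quad(x\le0).
\]
The web is linear in the coordinates $(y,f)$ for $x\ge0$, and in the coordinates
$(e^y,e^f)$ for $x\le0$. So at every point it agrees to infinite order with a
linear web. The ratio $f_x/f_y$ equals $(1+b'y)/(1+b)$ on the right and
$1+b'e^{-x-y}$ on the left. Hence $K\ne0$ for small $x\ne0$, and by Theorem
\ref{formula} the solution $\mu$ is unique on each side. By (\ref{lines}), it
tends to $0$ as $x\to0^+$ and to $1$ as $x\to0^-$. Therefore \emph{this web is
not linearizable near the origin}.

If $K\ne0$ only on a dense set, as here, then Theorem \ref{formula} shows that
the web is linearizable exactly when $L_1=L_2=0$ on that set and $\mu_0$ extends
smoothly to $M$. This covers all connected analytic webs with $K\not\equiv0$.

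\end{document}
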